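\documentclass[12pt,letterpaper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Convex Decoding in Memoryless Channels\\ Requires Low-Density Parity Checks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linear programming decoding corrects a constant fraction of random errors in suitable LDPC codes. We prove a converse that holds for all linear and semidefinite relaxations, including those that use auxiliary variables and are tailored to the code. If a relaxation of size $R$ decodes a linear code of length $n$ over a fixed memoryless binary-input output-symmetric channel with integrable log-likelihood ratio, then the code satisfies $\Omega(n)$ independent parity checks of weight $O(\log^{5/2}(R+n))$. If the code has no checks of comparable weight, then the optimum of the relaxation essentially repeats the received word. In particular, the threshold is zero for every relaxation of size $\exp(o(n^{2/5}))$ of a random linear code, and for every relaxation of size $\exp(n^{0.19})$ of a constant-rate Reed--Muller code.

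The proof shows that a positive semidefinite function on a code with large dual distance behaves, after slight smoothing, like a positive semidefinite function on the whole cube. The error is small enough to absorb the size of the relaxation.
\end{abstract}

\section{Introduction}\label{sec:intro}

Maximum-likelihood (ML) decoding of a binary code minimizes a linear function over the convex hull of the code. Feldman, Wainwright and Karger~\cite{FWK05} proposed to minimize the same function over a larger polytope with a short description. The resulting algorithm, LP-decoding, runs in polynomial time. Whenever it outputs a codeword, it also certifies that this codeword is an ML solution.

Nothing in this proposal restricts the code or the polytope. Any linear or semidefinite relaxation of any code gives a decoder with the same certificate, and we call such a decoder \emph{convex}. Nevertheless, the main results on correcting a constant fraction of errors concern Gallager's low-density parity-check (LDPC) codes~\cite{Gal63} and their relatives. Random linear codes and Reed--Muller codes achieve capacity under ML decoding (see~\cite{AS23} for the latter), but no efficient convex decoder with a positive threshold is known for them.

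One might hope that this is a defect of the relaxations that have been tried. Auxiliary variables can shorten the description of a polytope exponentially, and semidefinite constraints add further power. This paper shows that short parity checks are necessary for all such relaxations.

\subsection{Previous Results}

Feldman \emph{et al.}~\cite{FMSSW07} proved that LP-decoding corrects a constant fraction of errors in LDPC codes with good expansion. Koetter and Vontobel~\cite{KV06} obtained positive thresholds from logarithmic girth. Arora \emph{et al.}~\cite{ADS09} improved these thresholds for the binary symmetric channel (BSC). Halabi and Even~\cite{HE11} extended that analysis to memoryless binary-input output-symmetric (MBIOS) channels, reaching $\sigma=0.735$ for $(3,6)$-regular codes over the Gaussian channel. Feldman and Stein~\cite{FS05} approached capacity using expander codes with constant-size local codes.

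The negative results for noisy channels concern particular relaxations. Vontobel and Koetter~\cite{VK06} showed that the BSC threshold of the fundamental polytope is at most the reciprocal of the check degree. Related bounds in terms of the dual distance survive the addition of all redundant checks~\cite{ZSF12,BA14}. Ghazi and Lee~\cite{GL14} proved limitations of the Sherali--Adams and Lasserre hierarchies for random LDPC codes. Kashyap~\cite{Kas08} showed that the codes for which parity checks describe the convex hull exactly are asymptotically bad. Each of these arguments uses the explicit form of the constraints.

Lower bounds for arbitrary relaxations rest on factorizations of slack matrices~\cite{Yan91,FMPTW15,GPT13}. Lee, Raghavendra and Steurer~\cite{LRS15} obtained superpolynomial semidefinite lower bounds by approximating the factors with low-degree squares. Exponential semidefinite bounds were recently proved for the matching polytope~\cite{OAI26} and for constraint satisfaction problems~\cite{KL26}. These results show that a specific polytope is badly approximated in some direction. For decoding, one needs a bound that applies to a given code and to the random directions produced by a channel with arbitrarily low noise.

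\subsection{Our Contribution}

Let $\lambda\in\mathbb{R}^n$ be the vector of log-likelihood ratios (LLRs), and let $\hat y\in\{0,1\}^n$ be the bitwise hard decision. A convex decoder with relaxation $\Pol$ minimizes, over $z\in\Pol$, the \emph{discrepancy}
\[
\delta_\lambda(z)=\sum_{i=1}^n|\lambda_i|\,|z_i-\hat y_i| .
\]
On the BSC this is proportional to the $\ell_1$ distance from the received word. A code is \emph{$d$-wise uniform} if any $d$ or fewer coordinates of a random codeword are uniformly distributed. For a linear code, this means that the dual distance exceeds $d$. The size of a relaxation is defined in Section~\ref{sec:prelim}. Throughout, the transmitted codeword is uniformly random, and the channel has a nonzero integrable LLR.

\begin{theorem}\label{thm:main1}
Let $\C\subseteq\{0,1\}^n$ be a $d$-wise uniform code, not necessarily linear. Let $\Pol$ be a linear or semidefinite relaxation of $\C$ of size $R$.
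\begin{enumerate}
\item[1)] \textup{[finite length bound]} Suppose that $0<\eta<1$, $L\geqslant\max\{2,\ln(R+n)\}$, and
\[
d\geqslant 6000\,L^{5/2}\eta^{-3/2}.
\]
Then, for every realization of the channel noise, all but an $e^{-L}$ fraction of the transmitted codewords satisfy
\[
\inf_{z\in\Pol}\delta_\lambda(z)\leqslant\eta\|\lambda\|_1 .
\]
In particular, on the BSC every pattern of more than $\eta n$ errors defeats the decoder for all but an $e^{-L}$ fraction of the codewords.
\item[2)] \textup{[asymptotic bound]} Fix an MBIOS channel, and let $n\to\infty$ with $\ln(R+n)=o(d^{2/5})$. Then the decoder fails with probability tending to $1$. Moreover, $\frac1n\inf_{z\in\Pol}\delta_\lambda(z)\to0$ in probability.
\end{enumerate}
\end{theorem}

The last statement is stronger than a failure of exact recovery. On the BSC, every optimal point is within distance $o(n)$ of the received word, so almost none of the errors are corrected.

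Theorem~\ref{thm:main1} extends to a necessary condition on all linear codes. Let $\gamma$ be the LLR of one channel use given input $0$, let $\gamma^-=\max\{-\gamma,0\}$, and put
\[
\bar p=\E\gamma^-/\,\E|\gamma| .
\]
Channel symmetry gives $\bar p>0$. For the BSC with crossover probability $p<1/2$ we have $\bar p=p$.

\begin{theorem}\label{thm:main2}
Fix an MBIOS channel and a constant $0<a<\bar p$. There is a constant $K$ such that the following holds for all large $n$. Suppose that a linear code $\C$ of length $n$ has a relaxation of size $R$ whose decoder succeeds with probability at least $1/2$. Let $w=K\ln^{5/2}(R+n)$. Then,
\begin{enumerate}
\item[1)] every set of at most $an$ coordinates is disjoint from the support of some nonzero dual codeword of weight at most $w$;
\item[2)] the dual codewords of weight at most $w$ span a space of dimension greater than $an$.
\end{enumerate}
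\end{theorem}

Thus a linear code with a polynomial-size convex decoder is a subcode of a code that has linear redundancy and checks of polylogarithmic weight. Both theorems are unconditional. They permit arbitrary real coefficients and unlimited preprocessing of the code.

The main step is a dense model theorem, in the sense of~\cite{GT08,RTTV08}, for matrix-valued functions on a $d$-wise uniform set. The idea of replacing semidefinite factors by low-degree squares comes from~\cite{LRS15}. We need an error much smaller than $1/R$, and obtain it by alternately smoothing a function and subtracting a square (Lemma~\ref{lem:peel}). We have not compared this lemma with the proofs in~\cite{OAI26,KL26}, and we use no result of those papers.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:connections} proves a comparison theorem for small relaxations. Section~\ref{sec:bounds} derives Theorems~\ref{thm:main1} and~\ref{thm:main2} and treats specific codes. Section~\ref{sec:discussion} discusses the limits of the results. The appendices prove two auxiliary lemmas.

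\section{Preliminaries}\label{sec:prelim}

\paragraph{Codes and relaxations.}
A code is a nonempty set $\C\subseteq\{0,1\}^n$. If $\C$ is linear, then a set of coordinates of a random codeword is uniformly distributed exactly when that set contains the support of no nonzero dual codeword.

Let $\mathbb{S}^r$ denote the real symmetric $r\times r$ matrices, and $\mathbb{S}^r_+$ the positive semidefinite ones. We use the inner product $\langle A,B\rangle=\tr(AB)$ and the Frobenius norm $\|A\|$.

\begin{definition}
A set $\Pol$ with $\C\subseteq\Pol\subseteq[0,1]^n$ is a \emph{relaxation of $\C$ of size $R$} if $\Pol=\pi(\mathcal{L}\cap\mathbb{S}^R_+)$ for an affine subspace $\mathcal{L}\subseteq\mathbb{S}^R$ and an affine map $\pi$.
\end{definition}

A linear program with $R$ inequalities, and with any number of equations and auxiliary variables, has this form: place the slacks on the diagonal. Several semidefinite constraints can be combined as diagonal blocks. Imposing $\Pol\subseteq[0,1]^n$ adds at most $2n$ to the size.

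\paragraph{Convex decoding over memoryless channels.}
When $x\in\C$ is sent over an MBIOS channel, the LLRs are $\lambda_i=(-1)^{x_i}\gamma_i$. Here $\gamma_1,\ldots,\gamma_n$ are i.i.d.\ and independent of $x$, and we call them the \emph{noise}. We assume $0<\E|\gamma_i|<\infty$, which holds for the BSC and the binary-input Gaussian channel.

The decoder \emph{succeeds} if $x$ minimizes $\langle\lambda,z\rangle$ over $z\in\Pol$. Ties are counted in its favor. For $z\in[0,1]^n$ we have
\begin{equation}\label{eq:disc}
\langle\lambda,z\rangle-\langle\lambda,x\rangle=\sum_i\gamma_i|z_i-x_i|,
\qquad
\delta_\lambda(z)=\sum_i\big(\gamma_i|z_i-x_i|+\gamma_i^-\big).
\end{equation}
Hence the decoder fails whenever $\inf_{z\in\Pol}\delta_\lambda(z)<\sum_i\gamma_i^-$. A general relaxation need not respect the symmetries of the code, so we cannot assume that the all-zero word was sent.

\paragraph{Functions on the cube.}
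For $y\in\{0,1\}^m$ and $U\subseteq[m]$, let $y(U)=\bigoplus_{j\in U}y_j$ and $\chi_U(y)=(-1)^{y(U)}$. Every matrix-valued function on $\{0,1\}^m$ has an expansion $f=\sum_U\hat f(U)\chi_U$. Its \emph{degree} is the largest $|U|$ with $\hat f(U)\neq0$. We write $\|f\|_s=(\E_y\|f(y)\|^s)^{1/s}$, where $y$ is uniform.

The \emph{noise operator} is $\T_\rho f=\sum_U\rho^{|U|}\hat f(U)\chi_U$. It is self-adjoint for real $\rho$, and it never increases the degree. For $0\leqslant\rho\leqslant1$ it averages $f$ over independent bit flips. In that case it preserves pointwise semidefinite inequalities and does not increase any of the norms $\|\cdot\|_s$, $s\geqslant1$.

\section{On the Connections between Small Relaxations, Positive Functions, and Low-Degree Polynomials}\label{sec:connections}

Suppose that the code bits are short parities of an underlying vector $u$, and that $u$ is $d$-wise uniform. The next theorem says that a small relaxation behaves as if $u$ were unconstrained. The main case is $k=1$, with $u$ a subvector of the codeword.

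\begin{theorem}[comparison]\label{thm:compare}
Let $\Pol$ be a relaxation of $\C$ of size $R$, and let $x$ be uniform in $\C$. Let $u:\C\to\{0,1\}^m$ be such that $u(x)$ is $d$-wise uniform. Let $I\subseteq[n]$ and $k\geqslant1$. Suppose that for each $i\in I$ there is a set $U_i\subseteq[m]$, with $|U_i|\leqslant k$, such that $x_i=\bigoplus_{j\in U_i}u_j(x)$ for all codewords $x$.

Assume that $0<\eta<1$, $L\geqslant\max\{2,\ln R,\ln m\}$, and $d\geqslant6000\,L^{5/2}\eta^{-3/2}$. Then for every $\gamma\in\mathbb{R}^I$ and $v\in\{0,1\}^m$, with probability at least $1-e^{-L}$,
\begin{equation}\label{eq:compare}
\inf_{z\in\Pol}\sum_{i\in I}\gamma_i|z_i-x_i|\;\leqslant\;\sum_{i\in I}\gamma_i\,v(U_i)+k\eta\|\gamma\|_1 .
\end{equation}
\end{theorem}

We begin with two lemmas whose proofs are in the appendices. The first is the factorization theorem of~\cite{FMPTW15,GPT13}, with a rescaling in the spirit of~\cite{BDP15}.

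\begin{lemma}[bounded factorization]\label{lem:factor}
Let $|\C|\geqslant2$, and let $\Pol$ be a relaxation of $\C$ of size $R$. There are $1\leqslant r\leqslant R$ and $S:\C\to\mathbb{S}^r_+$, with $\tr S(x)\leqslant r$ for all $x$, such that the following holds. If $f$ is affine, $\inf_\Pol f=0$, and $f\leqslant W$ on $\C$, then some $A\in\mathbb{S}^r_+$ with $\tr A\leqslant W$ satisfies $f(x)=\langle S(x),A\rangle$ for all $x\in\C$.
\end{lemma}

The second lemma approximates a smoothed function by a low-degree polynomial. We use the fourth norm because the polynomial will be squared. The proof combines a case of Weissler's inequality~\cite{Wei79} with a conformal mapping argument, as in~\cite{MN14,EI20}.

\begin{lemma}[approximation in the fourth norm]\label{lem:approx}
Let $0<\tau<1$, let $D$ be a positive integer, and put
\[
\kappa=(\tau/2)^{3/2},\qquad\beta=\kappa^{-1}e^{-\kappa D}.
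\]
For every $f:\{0,1\}^m\to\mathbb{S}^r$ there is $g:\{0,1\}^m\to\mathbb{S}^r$ of degree at most $D$ such that $\|\T_{1-\tau}f-g\|_4\leqslant\beta\|f\|_4$.
\end{lemma}

In the next two lemmas we fix $\tau$ and $D$ with $\beta\leqslant1$, fix a positive integer $J$, and put
\[
\theta=(1-\tau)^J,\qquad\varepsilon=2^{-J}+6\beta\sqrt r .
\]
The following is the key lemma. Its approximating polynomial is positive semidefinite at \emph{every} point of the cube, and therefore at every point that comes from a codeword.

\begin{lemma}[positive approximation]\label{lem:peel}
Let $N:\{0,1\}^m\to\mathbb{S}^r$ have all eigenvalues in $[0,1]$ at every point, and let $\nu=\E\tr N$. There is $Q:\{0,1\}^m\to\mathbb{S}^r_+$ of degree at most $2D$ such that
\[
\|\T_\theta N-Q\|_2\leqslant\varepsilon\sqrt\nu .
\]
\end{lemma}

\begin{proof}
Write $\T=\T_{1-\tau}$. Define
\[
N_0=N,\qquad A_j=\T N_j,\qquad N_{j+1}=A_j-4^jA_j^2 ,
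\]
where the square is the pointwise matrix square. The map $t\mapsto t-4^jt^2$ sends $[0,4^{-j}]$ into $[0,4^{-j-1}]$. By induction, the eigenvalues of $N_j$ lie in $[0,4^{-j}]$, and $\E\tr N_j\leqslant\nu$. Consequently,
\begin{equation}\label{eq:norms}
\|N_j\|_2^2\leqslant4^{-j}\nu,
\qquad
\|N_j\|_4^4=\E(\tr N_j^2)^2\leqslant r\,16^{-j}\cdot4^{-j}\nu .
\end{equation}
Unrolling the recursion gives
\[
\T_\theta N=N_J+\sum_{j=0}^{J-1}4^j\,\T^{J-1-j}(A_j^2).
\]
By Lemma~\ref{lem:approx}, there is a symmetric-valued $g_j$ of degree at most $D$ with $\|A_j-g_j\|_4\leqslant\beta\|N_j\|_4$. Set
\[
Q=\sum_{j=0}^{J-1}4^j\,\T^{J-1-j}(g_j^2).
\]
This function has degree at most $2D$ and is positive semidefinite everywhere.

We have $A_j^2-g_j^2=A_j(A_j-g_j)+(A_j-g_j)g_j$. The Cauchy--Schwarz inequality and~\eqref{eq:norms} give
\[
\|A_j^2-g_j^2\|_2\leqslant\|A_j-g_j\|_4\big(\|A_j\|_4+\|g_j\|_4\big)\leqslant3\beta\|N_j\|_4^2\leqslant3\beta\,8^{-j}\sqrt{r\nu}.
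\]
Therefore
\[
\|\T_\theta N-Q\|_2\leqslant2^{-J}\sqrt\nu+3\beta\sqrt{r\nu}\sum_{j\geqslant0}2^{-j}=\varepsilon\sqrt\nu .\qedhere
\]
\end{proof}

We now transfer positive functions from the code to the cube. For a codeword $x$, abbreviate $\chi_U(u(x))$ to $\chi_U(x)$. For $S:\C\to\mathbb{S}^r$, define
\[
\hat S(U)=\E_x[S(x)\chi_U(x)],\qquad
\|S\|_\C=(\E_x\|S(x)\|^2)^{1/2},\qquad
S^\sharp=\sum_{|U|\leqslant2D}\hat S(U)\chi_U .
\]
We regard $S^\sharp$ as a function on $\{0,1\}^m$. If $4D\leqslant d$, then the characters with $|U|\leqslant2D$ are orthonormal on $\C$, and Bessel's inequality gives $\|S^\sharp\|_2\leqslant\|S\|_\C$. For a symmetric matrix $F$, let $F=F_+-F_-$ be its decomposition into positive and negative parts.

\begin{lemma}[dense model]\label{lem:model}
Assume that $4D\leqslant d$ and $2^{-m}\leqslant\varepsilon\leqslant1$. For every $S:\C\to\mathbb{S}^r_+$, the function $F=\T_\theta S^\sharp$ satisfies
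\[
\|F\|_2\leqslant\|S\|_\C,\qquad\|F_-\|_2\leqslant\varepsilon\sqrt{r+3m}\;\|S\|_\C .
\]
\end{lemma}

\begin{proof}
The first inequality follows from Bessel's inequality. For the second, normalize so that $\|S\|_\C=1$.

Fix $t>0$. Let $N(y)$ be the orthogonal projection onto the eigenvectors of $F(y)$ with eigenvalue below $-t$, and let $\nu(t)=\E\tr N$. Let $Q$ be given by Lemma~\ref{lem:peel}. Since $Q$ has degree at most $2D$,
\[
\E_y\langle S^\sharp(y),Q(y)\rangle=\sum_{|U|\leqslant2D}\langle\hat S(U),\hat Q(U)\rangle=\E_x\langle S(x),Q(u(x))\rangle\geqslant0 .
\]
It follows that
\[
-t\,\nu(t)\geqslant\E\langle F,N\rangle=\E\langle S^\sharp,\T_\theta N\rangle\geqslant-\varepsilon\sqrt{\nu(t)} .
\]
Thus $\nu(t)\leqslant\varepsilon^2/t^2$. We also have $\nu(t)\leqslant r$. Finally, $\nu(t)=0$ for $t\geqslant2^{m/2}$, because $\|F(y)\|^2\leqslant2^m\|F\|_2^2$. Splitting the integral at $t=\varepsilon$, we obtain
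\[
\|F_-\|_2^2=\int_0^\infty2t\,\nu(t)\,dt\leqslant r\varepsilon^2+2\varepsilon^2\ln\frac{2^{m/2}}{\varepsilon}\leqslant\varepsilon^2(r+3m).\qedhere
\]
\end{proof}

To prove the theorem, we evaluate the slack of the relaxation on a fictitious pair of codewords. Their underlying vectors differ by $v$ and a little noise. No such pair need exist in $\C$, but by Lemma~\ref{lem:model} the evaluation must still be almost nonnegative.

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Let $W=\|\gamma\|_1$. If $W=0$ or $k\eta\geqslant1$, then the right side of~\eqref{eq:compare} is nonnegative, and $z=x$ suffices. If $d\geqslant m$, then some codeword $z$ has $u(z)=u(x)\oplus v$, and this $z$ suffices. We may therefore assume that $W>0$, $k<1/\eta$, and $d<m$. In particular $|\C|\geqslant2$. Let $r$ and $S$ be given by Lemma~\ref{lem:factor}.

\emph{Step 1: parameters.} Choose
\[
J=\lceil7L\rceil\leqslant8L,\qquad\tau=\frac{\eta}{2J},\qquad D=\lceil7L/\kappa\rceil,\qquad\rho=\theta^2\geqslant1-\eta .
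\]
Then $1/\eta\leqslant1/\kappa\leqslant182(L/\eta)^{3/2}$. This gives $4D\leqslant d$ and
\[
k<1/\eta\leqslant1/\kappa\leqslant D\leqslant m\leqslant e^L .
\]
Hence $\beta\leqslant e^{-6L}$. Since $r\leqslant e^L$, $L\geqslant2$, and $J\leqslant m$, we get
\begin{equation}\label{eq:eps}
2^{-m}\leqslant\varepsilon\leqslant2^{-7L}+6e^{-5.5L}\leqslant\tfrac18e^{-3L}.
\end{equation}

\emph{Step 2: the slack matrix.} For $x\in\C$, the function $f_x(z)=\sum_{i\in I}\gamma_i|z_i-x_i|$ is affine on $[0,1]^n$, and its range has length $W$. Let $\mu(x)=\inf_\Pol f_x$. Let $\Omega\subseteq\C$ be the set of codewords that violate~\eqref{eq:compare}, and let $\omega=|\Omega|/|\C|$. Define
\[
M(x',x)=\mathbf{1}_\Omega(x)\big(f_x(x')-\mu(x)\big),\qquad x',x\in\C .
\]
By Lemma~\ref{lem:factor}, $M(x',x)=\langle S(x'),A(x)\rangle$, where $A(x)\in\mathbb{S}^r_+$, $\tr A(x)\leqslant W$, and $A$ vanishes outside $\Omega$. The Frobenius norm of a positive semidefinite matrix is at most its trace, so
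\[
\|S\|_\C\leqslant r,\qquad\|A\|_\C\leqslant W\sqrt\omega .
\]
With $x'$ and $x$ independent and uniform in $\C$, let
\[
\B=\sum_{|U|\leqslant2D}\rho^{|U|}\chi_U(v)\;\E\big[M(x',x)\chi_U(x')\chi_U(x)\big].
\]
We bound $\B$ from both sides.

\emph{Step 3: a lower bound from the factorization.} Put $F=\T_\theta S^\sharp$ and $G=\T_\theta A^\sharp$. By Parseval's identity,
\[
\B=\sum_{|U|\leqslant2D}\rho^{|U|}\chi_U(v)\langle\hat S(U),\hat A(U)\rangle=\E_y\langle F(y),G(y\oplus v)\rangle .
\]
The inner product of two positive semidefinite matrices is nonnegative. Lemma~\ref{lem:model} therefore gives
\begin{equation}\label{eq:lower}
\B\geqslant-\|F_-\|_2\|G\|_2-\|F\|_2\|G_-\|_2\geqslant-2\varepsilon r\sqrt{r+3m}\;W\sqrt\omega .
\end{equation}

\emph{Step 4: an upper bound from the objective.} For codewords $x'$ and $x$,
\[
f_x(x')=\sum_{i\in I}\gamma_i\,\frac{1-\chi_{U_i}(x')\chi_{U_i}(x)}{2}.
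\]
We have $|U_i|\leqslant k\leqslant D$, and the characters of degree at most $2D$ are orthonormal on $\C$. Averaging first over $x'$ yields
\[
\B=\omega\sum_{i\in I}\gamma_i\,\frac{1-\rho^{|U_i|}\chi_{U_i}(v)}{2}-\E\big[\mathbf{1}_\Omega(x)\mu(x)\big].
\]
The coefficient of $\gamma_i$ in the sum differs from $v(U_i)$ by $(1-\rho^{|U_i|})/2\leqslant k\eta/2$. On $\Omega$ we have $\mu(x)>\sum_i\gamma_iv(U_i)+k\eta W$. Hence
\begin{equation}\label{eq:upper}
\B\leqslant-\omega k\eta W/2\leqslant-\omega\eta W/2 .
\end{equation}
Combining~\eqref{eq:eps}, \eqref{eq:lower} and~\eqref{eq:upper}, we conclude that
\[
\omega\leqslant\frac{16\,\varepsilon^2r^2(r+3m)}{\eta^2}\leqslant16\cdot\frac{e^{-6L}}{64}\cdot e^{2L}\cdot4e^L\cdot e^{2L}=e^{-L}.\qedhere
\]
\end{proof}

\section{Proving Error Bounds Using the Comparison Theorem}\label{sec:bounds}

Theorem~\ref{thm:compare} holds for every fixed noise vector, and the noise is independent of the transmitted codeword. We may therefore condition on the noise and choose $v$ as a function of it.

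\subsection{Codes with Few Short Checks}

\begin{lemma}\label{lem:puncture}
Let $E\subsetneq[n]$, and suppose that the coordinates of $\C$ outside $E$ are $d$-wise uniform. Let $\Pol$, $R$, $L$, $\eta$ and $d$ satisfy the remaining hypotheses of Theorem~\ref{thm:main1}(1). Then for every noise vector $\gamma$, all but an $e^{-L}$ fraction of the codewords satisfy
\[
\inf_{z\in\Pol}\delta_\lambda(z)\leqslant\eta\|\gamma\|_1+\sum_{i\in E}|\gamma_i| .
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:compare} with $I=[n]\setminus E$, with $u(x)$ the restriction of $x$ to $I$, and with $k=1$. Let $v_i=1$ exactly when $\gamma_i<0$. Then $\sum_{i\in I}\gamma_iv_i=-\sum_{i\in I}\gamma_i^-$. By~\eqref{eq:disc} and~\eqref{eq:compare}, the infimum over $\Pol$ of the contribution of $I$ to $\delta_\lambda$ is at most $\eta\|\gamma\|_1$. A coordinate $i\in E$ contributes at most $|\gamma_i|$.
\end{proof}

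\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Part 1 is Lemma~\ref{lem:puncture} with $E=\emptyset$. On the BSC we may scale the noise to $\gamma_i=\pm1$, and then $\sum_i\gamma_i^-$ is the number of errors.

For part 2, take $L=\ln(R+n)$ and $\eta=(6000L^{5/2}/d)^{2/3}$, so that $L\to\infty$ and $\eta\to0$. By the law of large numbers, $\frac1n\|\gamma\|_1\to\E|\gamma|$ and $\frac1n\sum_i\gamma_i^-\to\E\gamma^->0$ in probability. Both claims follow from part 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\eta=(\bar p-a)/2$, $L=\ln(R+n)$, and $d=\lceil6000L^{5/2}\eta^{-3/2}\rceil$. Take $K=6001\,\eta^{-3/2}$, so that $d\leqslant w$.

Suppose that a set $E$ with $|E|\leqslant an$ meets the support of every nonzero dual codeword of weight at most $w$. Enlarging $E$, we may assume that $|E|=\lfloor an\rfloor$. The coordinates outside $E$ are then $d$-wise uniform. By Lemma~\ref{lem:puncture} and the law of large numbers, with probability $1-o(1)$,
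\[
\inf_{z\in\Pol}\delta_\lambda(z)\leqslant(\eta+a+o(1))\,n\,\E|\gamma|
\qquad\text{and}\qquad
\sum_i\gamma_i^-=(\bar p+o(1))\,n\,\E|\gamma| .
\]
The error terms depend only on $n$, $a$ and the channel. Since $\eta+a<\bar p$, the decoder fails with probability $1-o(1)$. This contradiction proves part 1.

For part 2, let $V$ be the span of the dual codewords of weight at most $w$. Choose an information set $E$ for $V$. Then $|E|=\dim V$, and every nonzero word of $V$ is nonzero on $E$. By part 1, $\dim V>an$.
\end{proof}

\subsection{Analysis for Specific Codes}

\subsubsection{Random and Algebraic Codes}

\begin{corollary}\label{cor:families}
Fix an MBIOS channel. In each of the following cases, every convex decoder of size $R$ fails with probability $1-o(1)$.
\begin{enumerate}
\item[1)] Almost every linear code of a fixed rate in $(0,1)$, with $R=\exp(o(n^{2/5}))$.
\item[2)] Reed--Muller codes of rate bounded away from zero, with $R\leqslant\exp(n^b)$ for a fixed $b<1/5$.
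\item[3)] Binary images of full-length Reed--Solomon codes of rate bounded away from zero, with $R\leqslant\exp(n^b)$ for a fixed $b<2/5$.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:main1}(2). In the first case the dual distance is $\Omega(n)$, by the Gilbert--Varshamov argument. In the second case the order $s$ of the code is at least $\frac12\log_2n-O(\sqrt{\log n})$, and the dual distance is $2^{s+1}\geqslant n^{1/2-o(1)}$. In the third case the dimension over the symbol field is $\Omega(n/\log n)$, and any set of that many symbols is uniformly distributed.
\end{proof}

The first case is the problem of learning parities with noise, with a linear number of samples. The relaxation may be chosen after the sample vectors are known.

\subsubsection{Concatenated Codes}

A concatenated code has many short checks, so Theorem~\ref{thm:main1} does not apply to it. Theorem~\ref{thm:compare} still shows that a small relaxation can make almost no use of an algebraic outer code.

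\begin{corollary}\label{cor:concat}
Let $\C$ be the concatenation of an outer code of length $n_0$ over $\mathbb{F}_2^k$, in which any $d$ symbols are uniform, with a linear $[\ell,k]$ inner code. Consider a BSC. Let $q>0$ be the probability that, in a given block, some inner codeword is strictly closer to the received block than the transmitted one. If $L\geqslant\max\{2,\ln(R+n_0\ell)\}$ and
\[
d\geqslant6000\,L^{5/2}(2k\ell/q)^{3/2},
\]
then every convex decoder of size $R$ fails with probability at least $1-e^{-L}-e^{-qn_0/8}$.
\end{corollary}

\begin{proof}
Let $u(x)$ be the outer codeword, written in bits. It is $d$-wise uniform, and each code bit is a parity of at most $k$ of its bits. Scale the noise to $\gamma_i=\pm1$, and put $\eta=q/(2k\ell)$. Then $k\eta\|\gamma\|_1=qn_0/2$.

In each block, choose the bits of $v$ to minimize $\sum_i\gamma_iv(U_i)$. The minimum is never positive, and it is at most $-1$ when a strictly closer inner codeword exists. By the Chernoff bound, more than $qn_0/2$ blocks are of this kind, except with probability $e^{-qn_0/8}$. The right side of~\eqref{eq:compare} is then negative.
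\end{proof}

For example, take a constant-rate Reed--Solomon outer code and $k,\ell=\Theta(\log n)$, as in Forney's construction~\cite{For66}. Algebraic decoding corrects a constant fraction of wrong inner blocks. In contrast, every relaxation of size $\exp(n^b)$ with $b<1/10$ fails as soon as $q\geqslant n^{-1/2}$.

\section{Discussion}\label{sec:discussion}

The results of~\cite{KV06,ADS09,HE11} show that short checks and large girth suffice for convex decoding at constant noise. We have shown that short checks are necessary, whatever relaxation is used. A code whose dual distance is a power of $n$ has no convex decoder of polynomial or quasi-polynomial size with a positive threshold.

The bounds are optimal up to the values of the exponents. Fix a channel and a positive rate below its capacity. A random linear code of length $\ell$ and of that rate has dual distance $\Omega(\ell)$ and ML error probability $e^{-\Omega(\ell)}$. Take the direct sum of $n/\ell$ copies of such a code, where $\ell$ is at least a large multiple of $\ln n$. Its convex hull is a product of polytopes with at most $2^\ell$ vertices each. This gives a linear program of size at most $n2^\ell$ that decodes with vanishing error probability. Thus the exponent $2/5$ in Theorem~\ref{thm:main1} cannot be raised above $1$, and the exponent $5/2$ in Theorem~\ref{thm:main2} cannot be lowered below $1$.

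\paragraph{Future directions:}
We do not determine the optimal exponent. The loss has two sources. Lemma~\ref{lem:peel} divides the available noise among about $L$ rounds, and Lemma~\ref{lem:approx} pays the power $3/2$ for working in the fourth norm. It is natural to expect that random linear codes require size $2^{\Omega(n)}$.

The erasure channel is not covered, because its LLRs are infinite and our argument perturbs every coordinate. Nor do the theorems determine the best convex decoder for a code that has many short checks. In particular, they leave open whether some code has a convex decoder of size polynomial in $1/\epsilon$ at gap $\epsilon$ from the capacity of the BSC or the Gaussian channel. We do not know the answer to this question.

\appendix

\section{Bounded Factorizations of Relaxations}\label{app:factor}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Let $\mathcal{K}=\mathcal{L}\cap\mathbb{S}^R_+$. Since $\mathcal{K}$ is convex, a matrix of maximal rank in $\mathcal{K}$ has a range that contains the ranges of all the others. Restrict all matrices, and the affine space $\mathcal{L}$, to this range. Now $\mathcal{K}$ contains a positive definite matrix.

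The semidefinite program $\inf_{Z\in\mathcal{K}}f(\pi(Z))$ is strictly feasible and has value $0$. By strong duality, its dual optimum is attained and equals $0$. This means that there is a positive semidefinite $A_0$ with
\[
f(\pi(Z))=\langle Z,A_0\rangle\qquad\text{for all }Z\in\mathcal{L}.
\]

For each $x\in\C$, choose $Z_x\in\mathcal{K}$ with $\pi(Z_x)=x$, independently of $f$. Compress the matrices $Z_x$ and $A_0$ to the sum of the ranges of the $Z_x$. This does not change $\langle Z_x,A_0\rangle$. Let $r$ be the dimension of that sum. We have $r\geqslant1$ because $|\C|\geqslant2$.

Let $Z_*$ maximize the determinant over the convex hull of the $Z_x$. It is positive definite, since the average of the $Z_x$ is. The derivative of $\ln\det$ at $Z_*$ in the direction $Z_x-Z_*$ is nonpositive, so $\tr(Z_*^{-1}Z_x)\leqslant r$. Set
\[
S(x)=Z_*^{-1/2}Z_xZ_*^{-1/2},\qquad A=Z_*^{1/2}A_0Z_*^{1/2}.
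\]
Then $\langle S(x),A\rangle=f(x)$ and $\tr S(x)\leqslant r$. Finally, $\tr A=\langle Z_*,A_0\rangle$ is a convex combination of values of $f$ on $\C$, so it is at most $W$.
\end{proof}

\section{Low-Degree Approximation in the Fourth Norm}\label{app:approx}

\subsection{Complex Noise}

Allow complex matrices, with the Hermitian Frobenius inner product, and a complex noise parameter $\xi$. We claim that
\begin{equation}\label{eq:lens}
\|\T_\xi f\|_4\leqslant\|f\|_4\qquad\text{whenever}\qquad|1-\xi^2|\leqslant2(1-|\xi|^2).
\end{equation}
The operator $\T_\xi$ is a product of operators that each act on one coordinate. It therefore suffices to treat $m=1$. Write $f=a+b\chi$ and $\zeta=\tr(a^*b)$. Then
\[
\|\T_\xi f\|_4^4=\big(\|a\|^2+|\xi|^2\|b\|^2\big)^2+4\big(\operatorname{Re}(\xi\zeta)\big)^2 .
\]
Use $|\xi|\leqslant1$, the inequality $|\zeta|\leqslant\|a\|\|b\|$, and the identity $2(\operatorname{Re}s)^2=|s|^2+\operatorname{Re}(s^2)$. They give
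\begin{align*}
\|f\|_4^4-\|\T_\xi f\|_4^4
&\geqslant2(1-|\xi|^2)\|a\|^2\|b\|^2+2(1-|\xi|^2)|\zeta|^2+2\operatorname{Re}\big((1-\xi^2)\zeta^2\big)\\
&\geqslant\big(4(1-|\xi|^2)-2|1-\xi^2|\big)|\zeta|^2\;\geqslant\;0 .
\end{align*}
This proves~\eqref{eq:lens}.

\subsection{Constructing the Polynomial}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Define a holomorphic function $\varphi$ on the open unit disc by
\[
\frac{1+\varphi(s)}{1-\varphi(s)}=\Big(\frac{1+s}{1-s}\Big)^{2/3},
\]
using the principal branch. We have $\varphi(0)=0$, and the Taylor coefficients of $\varphi$ are real. For $\xi=\varphi(s)$, the argument of $(1+\xi)/(1-\xi)$ lies in $(-\pi/3,\pi/3)$. The cosine of this argument is $(1-|\xi|^2)/|1-\xi^2|$. Hence~\eqref{eq:lens} applies to every such $\xi$.

Expand
\[
\T_{\varphi(s)}f=\sum_U\varphi(s)^{|U|}\hat f(U)\chi_U=\sum_{j\geqslant0}s^jh_j .
\]
Since $\varphi(0)=0$, the function $h_j$ has degree at most $j$. Its values are real symmetric matrices. By~\eqref{eq:lens} and Cauchy's integral formula, $\|h_j\|_4\leqslant\|f\|_4$.

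Let $t=(2-\tau)/\tau\in(1,2/\tau)$ and $s_0=(t^{3/2}-1)/(t^{3/2}+1)$. Then $\varphi(s_0)=1-\tau$, and
\[
1-s_0=\frac{2}{t^{3/2}+1}\geqslant t^{-3/2}\geqslant\kappa .
\]
The function $g=\sum_{j\leqslant D}s_0^jh_j$ has degree at most $D$ and satisfies
\[
\|\T_{1-\tau}f-g\|_4\leqslant\frac{s_0^{D+1}}{1-s_0}\,\|f\|_4\leqslant\kappa^{-1}e^{-\kappa D}\|f\|_4 .\qedhere
\]
\end{proof}

\end{document}
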